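\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\title[Principal and complementary series of hyperbolic groups]{Principal and complementary series of hyperbolic groups with application to absolutely continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\norm}[1]{\lVert#1\rVert}
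\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\bd}{\partial}
\newcommand{\ov}{\overline}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\begin{abstract}
We show that the Green function of a finitely supported symmetric random walk on a non-elementary hyperbolic group extends holomorphically around the top of the spectrum, as a function of the square root of the spectral parameter. This gives every such group a principal and a complementary series of irreducible unitary representations, with asymptotic Schur orthogonality relations for the principal series. As an application, the Markov operator has an interval of purely absolutely continuous spectrum, over which the regular representation is the direct integral of the principal series.
\end{abstract}

\maketitle

\section{Introduction}

The regular representation of a non-abelian free group can be decomposed by diagonalizing the simple random walk. The spectrum is absolutely continuous, and each of its points carries an irreducible representation on the boundary of the tree. These form the \emph{principal series}. Just beyond the edge of the spectrum the same spherical functions remain positive definite, and define the \emph{complementary series} \cite{FTP}. The theory extends to anisotropic walks \cite{Aomoto,FTS}. It depends on the Green function being algebraic, a feature of finitely supported walks on trees \cite{Lalley}.

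For a general hyperbolic group, the quasi-regular representations on the boundary play the role of the endpoint of the principal series. They are irreducible \cite{BM,Garncarek}. Boyer and Garncarek \cite{BG} proved that they satisfy asymptotic Schur orthogonality relations, and that for free groups they are \emph{monotonous} in the sense of Kuhn and Steger \cite{KS}: they can be realized on the boundary in only one way. Complementary series were constructed in \cite{Boucher,BP} under positivity hypotheses, such as conditional negativity of the metric. On the spectral side, Gou\"ezel and Lalley \cite{GL} and Gou\"ezel \cite{Gouezel} found the leading singularity of the Green function, approaching the spectrum from outside along the real axis.

In this paper we continue the Green function into the spectrum, and construct both series near their common endpoint for all hyperbolic groups. Let $\Gamma$ be a non-elementary hyperbolic group, and let $\mu$ be a symmetric probability measure whose support is finite and generates $\Gamma$. Let $P$ be the associated Markov operator on $\ell^2(\Gamma)$, put $\rho=\norm{P}$, and let $R_E=(E-P)^{-1}\delta_1$ be the Green function. Our main result is the following Continuation Theorem; its full form is Theorem~\ref{thm:continuation}.

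\begin{theorem*}
There exists $\epsilon>0$ such that for every $g\in\Gamma$ the function $s\mapsto R_{\rho+s^2}(g)$ extends from the half-disc $\{\abs{s}<\epsilon,\ \Re s>0\}$ to a nowhere vanishing holomorphic function $G_s(g)$ on the disc $\{\abs{s}<\epsilon\}$.
\end{theorem*}

The difference of the two branches defines the \emph{spherical functions}
\[
\varphi_s(g)=\frac{G_{-s}(g)-G_s(g)}{G_{-s}(1)-G_s(1)}.
\]
In the next two statements $\epsilon$ is sufficiently small.

\begin{theorem*}
If $s$ is real or imaginary and $0<\abs{s}<\epsilon$, then $\varphi_s$ is positive definite, and the associated unitary representation $\pi_s$ is irreducible. The representations $\pi_s$ and $\pi_{s'}$ are equivalent if and only if $s'=\pm s$. For imaginary $s$, the representation $\pi_s$ is tempered and has two inequivalent perfect boundary realizations. For real $s$ it is not tempered.
\end{theorem*}

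Both realizations appear in the asymptotic Schur orthogonality relations for the principal series (Theorem~\ref{thm:schur}). These have the two-term form obtained for free groups by Hebisch, Kuhn and Steger \cite{HKS}, in contrast with the one-term relations of \cite{BG}. Our application concerns the regular representation.

\begin{theorem*}
The operator $P$ has purely absolutely continuous spectrum in $(\rho-\epsilon^2,\rho]$. The density of its spectral measure there is $\sqrt{\rho-E}$ times a positive real-analytic function. The corresponding spectral subspace of $\ell^2(\Gamma)$ is the direct integral of the representations $\pi_{it}$, $0<t<\epsilon$.
\end{theorem*}

This covers surface groups, the regular tessellations of the hyperbolic plane, and hyperbolic groups with property (T). It also turns the local limit theorem of \cite{Gouezel} into a complete asymptotic expansion. We know of no earlier proof that absolutely continuous spectrum exists for all such walks, even on a surface group. Our results are confined to a neighborhood of $\rho$, and we make no claim about the rest of the spectrum.

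The proof treats the identity $\bd_ER_E=-R_E*R_E$ as an autonomous differential equation for $\log R_E$ in a Banach space of functions on $\Gamma$. The convolution diverges at $E=\rho$, but the divergence is a simple pole coming from one eigenvalue of a transfer operator. A change of time removes the pole, and the new equation can be solved in complex time. The use of this identity together with transfer operators goes back to \cite{GL,Gouezel}, and our essential input is the strong Ancona inequality of \cite{Gouezel}. To solve the equation we let the H\"older exponent decrease with time, as in the abstract Cauchy--Kovalevskaya theorem \cite{Nishida}.

\subsection{Organization}

Section~\ref{sec:setting} recalls the results of Gou\"ezel and introduces two spaces of functions. In Section~\ref{sec:poincare} we continue Poincar\'e series meromorphically and deduce an equidistribution lemma. Section~\ref{sec:continuation} contains the proof of the Continuation Theorem. The two series of representations are studied in Section~\ref{sec:series}, and the application to the spectrum is given in Section~\ref{sec:spectrum}.

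\section{The setting}\label{sec:setting}

\subsection{Conventions for estimates}

We fix $\Gamma$, $\mu$, and a word metric $d$ on $\Gamma$. We write $a\prec b$, or $a=O(b)$, if $\abs{a}\leq Cb$ with $C$ depending only on these data. Further dependence of $C$ is indicated by subscripts, and $a\asymp b$ means that $a\prec b$ and $b\prec a$. For a function $F$ on $\Gamma$ we put $F(x,y)=F(x^{-1}y)$.

\subsection{Hyperbolicity}

Write $\abs{g}=d(1,g)$, and $x\sim x'$ if $d(x,x')=1$. The Gromov product is
\[
(x,y)_w=\tfrac12\big(d(x,w)+d(y,w)-d(x,y)\big),
\]
with the subscript omitted when $w=1$. Let $\ov\Gamma=\Gamma\cup\bd\Gamma$ be the Gromov compactification. We use three standard facts.

First, given a geodesic $[x,y]$ and $z\in\Gamma$, there is a vertex $w\in[x,y]$ with $(x,z)_w\prec1$ and $(y,z)_w\prec1$. We call it a \emph{projection} of $z$. It satisfies $d(w,z)=(x,y)_z+O(1)$.

Second, for every $z\in\Gamma$ there is $\xi\in\bd\Gamma$ with $(z,\xi)=\abs{z}+O(1)$.

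Third, by \cite[Lemma 2.4]{Gouezel} there is a constant $C_0$ such that for all $u,z\in\Gamma$ one can find $a\in\Gamma$ with
\begin{equation}\label{eq:extension}
\abs{a}\leq C_0\qquad\text{and}\qquad\abs{uaz}\geq\abs{u}+\abs{z}.
\end{equation}

\subsection{The Green function}

The Markov operator $Pv(x)=\sum_y\mu(x,y)v(y)$ is self-adjoint and commutes with left translations. Since $\Gamma$ is not amenable, $\rho<1$. For $E\geq\rho$ we have $R_E=\sum_{n\geq0}E^{-n-1}\mu^{*n}$, and the series converges also at $E=\rho$. The kernel $R_E(x,y)$ is positive and symmetric. As $PR_E\leq ER_E$, we have $R_E(x,y)\asymp R_E(x',y)$ for $x\sim x'$ and $E\in[\rho,1]$.

\begin{theorem}[{Gou\"ezel \cite[Theorems 2.9 and 3.1]{Gouezel}}]\label{thm:gouezel}
There is $\alpha>0$ such that for $E\in[\rho,1]$, $x\sim x'$ and $y\sim y'$,
\[
\frac{R_E(x,y)R_E(x',y')}{R_E(x',y)R_E(x,y')}-1\prec e^{-3\alpha d(x,y)}.
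\]
Moreover, $-(E-\rho)^{1/2}\bd_ER_E(1)$ has a finite positive limit as $E\downarrow\rho$.
\end{theorem}

We fix this $\alpha$ for the rest of the paper.

\subsection{Potentials and test functions}

For $\theta\in[\alpha,3\alpha]$, let $\cB_\theta$ be the space of functions $F\colon\Gamma\to\CC$ with $F(g)=F(g^{-1})$ for which the norm
\[
\norm{F}_\theta=\max_{\abs{g}\leq1}\abs{F(g)}+\sup_{x\sim x',\,y\sim y'}e^{\theta d(x,y)}\abs{\Delta F}
\]
is finite. Here
\[
\Delta F=F(x,y)-F(x',y)-F(x,y')+F(x',y')
\]
is the \emph{mixed difference}. The norms increase with $\theta$.

\begin{lemma}\label{lem:potential}
Let $\norm{F}_\theta\leq1$, and let $x\sim x'$. Then
\begin{enumerate}
\item $F(x,y)-F(x',y)-F(x,z)+F(x',z)\prec e^{-\theta(y,z)_x}$;
\item $F(x,y)-F(x',y)\prec1$, and hence $F(g)\prec1+\abs{g}$;
\item if $(x,y)_w\leq D$, then $F(x,y)-F(x,w)-F(w,y)\prec_D1$;
\item if $w$ is a projection of $z$ to $[x,y]$, then
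\[
F(x,z)+F(z,y)-F(x,y)=2F(w,z)+O(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y_0,\dots,y_m$ be a geodesic from $y$ to $z$. The triangle inequality gives $d(x,y_k)\geq(y,z)_x+\abs{k-(x,z)_y}$, and (1) follows by adding the mixed differences along this geodesic. Taking $z=x$ gives (2). For (3), let $x_0,\dots,x_m$ be a geodesic from $w$ to $x$. Then $(w,y)_{x_k}\geq k-D$, and we add the estimates (1) for the edges $x_k\sim x_{k+1}$ and the pair $w,y$. Finally, (4) is (3) applied three times.
\end{proof}

In particular, $\cB_\theta$ is a Banach space. Put
\[
F^E=\log R_E,\qquad F_0=F^\rho,\qquad\ell=-F^1.
\]
By Theorem~\ref{thm:gouezel}, the family $(F^E)_{E\in[\rho,1]}$ is bounded in $\cB_{3\alpha}$. It converges to $F_0$ pointwise as $E\downarrow\rho$, and therefore
\begin{equation}\label{eq:FE-converges}
\lim_{E\downarrow\rho}\norm{F^E-F_0}_{2\alpha}=0.
\end{equation}
The function $\ell$ will serve as a smoothed word length. Since $\mu$ has finite support and $\mu^{*n}(g)\leq\rho^n$, there is $c>0$ with
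\begin{equation}\label{eq:ell}
\ell(g)\geq c\abs{g}-O(1).
\end{equation}

Our test functions form the Banach algebra $\cA$ of functions $f\colon\Gamma\to\CC$ with
\[
\norm{f}_{\cA}=\norm{f}_\infty+\sup_{z\sim z'}e^{\alpha\abs{z}}\abs{f(z)-f(z')}<\infty.
\]
It is stable under left translations. As in Lemma~\ref{lem:potential}(1), we have $f(y)-f(z)\prec\norm{f}_{\cA}e^{-\alpha(y,z)}$. Thus $\cA\subseteq C(\ov\Gamma)$, and the unit ball of $\cA$ is compact in the uniform norm.

By Lemma~\ref{lem:potential}, for fixed $x$ the linear map $F\mapsto F(x,\cdot)-F(1,\cdot)$ is bounded from $\cB_\alpha$ to $\cA$. Hence the \emph{Martin kernel}
\[
K_F(x,z)=e^{F(x,z)-F(1,z)}
\]
defines an element $K_F(x,\cdot)$ of $\cA$ which depends holomorphically on $F\in\cB_\alpha$.

The algebra $\cA$ is dense in $C(\ov\Gamma)$ by the Stone--Weierstrass theorem. Indeed, it contains the finitely supported functions. If $\xi\neq\xi'$ are boundary points and $x$ lies on a geodesic ray from $1$ to $\xi$, then $\ell(x,\cdot)-\ell(1,\cdot)$ equals $-\ell(x)+O(1)$ at $\xi$ and $\ell(x)+O_{\xi,\xi'}(1)$ at $\xi'$. So it separates these points when $\abs{x}$ is large.

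\section{Poincar\'e series and equidistribution}\label{sec:poincare}

For $F\in\cB_\alpha$ consider the Poincar\'e series
\[
m_F(f)=\sum_{z\in\Gamma}e^{2F(z)}f(z).
\]
We will show that it is meromorphic in $F$ near $F_0$. A complex measure $\nu$ on $\bd\Gamma$ is called \emph{$F$-conformal} if $x_*\nu=K_F(x,\cdot)^2\nu$ for all $x\in\Gamma$.

\begin{proposition}\label{prop:poincare}
There is $\delta>0$ such that the ball $\Omega=\{F\in\cB_\alpha:\norm{F-F_0}_\alpha<2\delta\}$ carries bounded holomorphic maps $\lambda\colon\Omega\to\CC$ and $M\colon\Omega\to\cA^*$ with $\lambda(F_0)=1$ and the following properties.
\begin{enumerate}
\item If $F$ is real, then $\lambda(F)$ is real. In this case $m_F(\one)\asymp(1-\lambda(F))^{-1}$ when $\lambda(F)<1$, and $m_F(\one)=\infty$ otherwise.
\item If $e^{2F}\in\ell^1(\Gamma)$, then $M_F=(1-\lambda(F))m_F$.
\item The space of $F$-conformal measures has dimension at most one, and is zero unless $\lambda(F)=1$.
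\end{enumerate}
\end{proposition}

The proof uses a transfer operator built from a partition of unity. This avoids the geodesic automaton, which need not be transitive.

\subsection{The transfer operator}

By Lemma~\ref{lem:potential}(4) and \eqref{eq:ell}, the quantity $\ell(g)+\ell(z)-\ell(gz)$ is bounded in terms of $(g^{-1},z)$, and tends to infinity with it. Composing it with a Lipschitz cutoff, we obtain functions $\chi(g,\cdot)\in\cA$ with values in $[0,1]$, and a constant $C_1\geq C_0$, such that
\[
(g^{-1},z)\leq C_0\implies\chi(g,z)=1,\qquad\chi(g,z)>0\implies(g^{-1},z)\leq C_1.
\]
Fix an integer $N\geq2C_1+1$, let $\Sigma=\{g:N\leq\abs{g}\leq2N\}$, and for $g\in\Sigma$ put
\[
p(g,z)=\frac{\chi(g,z)}{\max\{1,\sum_{h\in\Sigma}\chi(h,h^{-1}gz)\}},\qquad
\kappa(w)=1-\sum_{g\in\Sigma}p(g,g^{-1}w).
\]
Then $p(g,\cdot)\in\cA$, and
\begin{equation}\label{eq:outward}
p(g,z)>0\implies\abs{gz}\geq\abs{z}+1.
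\end{equation}
The function $\kappa$ is nonnegative and $\kappa(1)=1$. It vanishes for $\abs{w}\geq N$, because $\chi(g,g^{-1}w)=1$ for a prefix $g$ of $w$ of length $N$. Define
\[
\cL_Ff(z)=\sum_{g\in\Sigma}p(g,z)\,e^{2F(gz)-2F(z)}f(gz).
\]
This is a bounded operator on $\cA$, depending holomorphically on $F\in\cB_\alpha$. It acts on $C(\ov\Gamma)$ by the same formula. The substitution $w=gz$ gives
\begin{equation}\label{eq:renewal}
m_F(\cL_Ff)=m_F(f)-m_F(\kappa f)
\end{equation}
whenever $m_F(f)$ converges absolutely.

\begin{lemma}\label{lem:gap}
The operator $\cL=\cL_{F_0}$ on $\cA$ has an algebraically simple eigenvalue $\lambda_0>0$, with an eigenfunction strictly positive on $\ov\Gamma$. The rest of its spectrum lies in a disc of radius smaller than $\lambda_0$.
\end{lemma}

\begin{proof}
We first claim that if $V\subseteq\ov\Gamma$ is a neighborhood of a point $\xi\in\bd\Gamma$, then
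\begin{equation}\label{eq:primitive}
\inf_{z\in\Gamma}\cL^n\one_V(z)>0\quad\text{for all large }n.
\end{equation}
Let $u$ be the point of length $nN$ on a geodesic ray from $1$ to $\xi$. Given $z$, take $a$ from \eqref{eq:extension} and put $g=ua$. Then $nN\leq\abs{g}\leq2nN$ and $\abs{gz}\geq\abs{g}+\abs{z}-C_0$. Cut a geodesic word for $g$ into pieces $g=g_n\cdots g_1$ with $g_k\in\Sigma$. The triangle inequality gives $(g_k^{-1},g_{k-1}\cdots g_1z)\leq C_0$ for each $k$, so the corresponding weights $p$ are at least $1/\abs{\Sigma}$. Also $(u,gz)\geq nN-C_0$, so $gz\in V$ if $n$ is large. This proves \eqref{eq:primitive}.

Put $\lambda_0=\lim\norm{\cL^n\one}_\infty^{1/n}$. It is positive, since $\inf\cL\one>0$ by the same construction. We may write $\cL^nf(z)=\sum_ua_u(z)f(uz)$, a finite sum with nonnegative $a_u\in\cA$. By \eqref{eq:outward}, $a_u(z)>0$ implies $\abs{uz}\geq\abs{z}+n$. Hence
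\[
\norm{\cL^nf}_{\cA}\leq e^{-\alpha n}\norm{\cL^n\one}_\infty\norm{f}_{\cA}+C_n\norm{f}_\infty.
\]
By Hennion's theorem \cite{Hennion}, this inequality and the compactness of the unit ball of $\cA$ in the uniform norm bound the essential spectral radius by $e^{-\alpha}\lambda_0$. Eigenvalues have modulus at most $\lambda_0$, so $\lambda_0$ is the spectral radius, and there is an eigenvalue of this modulus.

Let $f$ be an eigenfunction for such an eigenvalue. It cannot vanish identically on $\bd\Gamma$. Otherwise $f(z)\prec_fe^{-\alpha\abs{z}}$, which gives $\norm{\cL^nf}_\infty\prec_fe^{-\alpha n}\norm{\cL^n\one}_\infty$. Moreover, for $t>\lambda_0$ the Neumann series gives
\[
\abs{f}\leq(t-\lambda_0)\norm{f}_\infty(t-\cL)^{-1}\one.
\]
Thus $(t-\cL)^{-1}\one$ has a pole at $\lambda_0$, and its leading coefficient is a nonnegative eigenfunction $h$. By \eqref{eq:primitive}, $h$ is strictly positive on $\ov\Gamma$.

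Now $Tf=\cL(hf)/(\lambda_0h)$ is a Markov operator on $\ov\Gamma$, so its eigenvalues of modulus one have no Jordan blocks. Suppose that $Tf=\zeta f$, with $\abs{\zeta}=1$ and $f(z_0)=\norm{f}_\infty=1$ for some $z_0\in\ov\Gamma$. Then $f=\zeta^n$ on the support of $T^n(z_0,\cdot)$. By \eqref{eq:primitive}, this support meets any closed neighborhood of any boundary point for all large $n$. Hence $\zeta=1$ and $f=1$ on $\bd\Gamma$. The previous paragraph, applied to $h(f-\one)$, shows that $f=\one$.
\end{proof}

\subsection{Continuation of Poincar\'e series}

\begin{proof}[Proof of Proposition~\ref{prop:poincare}]
By Lemma~\ref{lem:gap} and analytic perturbation theory \cite[Chapter VII]{Kato}, on a small ball $\Omega$ we have
\[
\cL_F=\lambda(F)\Pi_F+Q_F.
\]
Here $\Pi_F$ is a rank one projection with $\Pi_FQ_F=Q_F\Pi_F=0$, all three terms are bounded and holomorphic in $F$, and the spectrum of $Q_F$ lies in a fixed disc of radius smaller than $\lambda_0$. For real $F$, the eigenvalue $\lambda(F)$ is positive, and $h_F=\Pi_F\one$ satisfies $h_F\asymp1$.

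If $f$ has finite support, then $\cL_F^nf=0$ for large $n$ by \eqref{eq:outward}. So \eqref{eq:renewal} gives $m_F(f)=\sum_{n\geq0}m_F(\kappa\cL_F^nf)$. For real $F$ this extends to all $f\geq0$ by monotone convergence. Taking $f=h_F$ proves (1).

For $E>\rho$, the sum $m_{F^E}(\one)=-\bd_ER_E(1)$ is finite. By Theorem~\ref{thm:gouezel} it tends to infinity as $E\downarrow\rho$. Together with (1) and \eqref{eq:FE-converges}, this yields $\lambda(F_0)=1$.

After shrinking $\Omega$, the operator
\[
T_F=\Pi_F+(1-\lambda(F))(1-Q_F)^{-1}(1-\Pi_F)
\]
is therefore bounded and holomorphic in $F$. It satisfies $(1-\cL_F)T_F=1-\lambda(F)$. We set $M_F(f)=m_F(\kappa T_Ff)$, which is a finite sum, and (2) follows from \eqref{eq:renewal}.

Finally, let $\nu$ be $F$-conformal. The substitution leading to \eqref{eq:renewal} gives $\nu(\cL_Ff)=\nu(f)$, as $\kappa$ vanishes on $\bd\Gamma$. The range of $1-\cL_F$ is all of $\cA$ if $\lambda(F)\neq1$, and has codimension one otherwise. Since $\cA$ is dense in $C(\ov\Gamma)$, we obtain (3).
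\end{proof}

\subsection{Equidistribution}

The next lemma is a two-sided version of Patterson's construction \cite{Patterson}, with complex weights.

\begin{lemma}\label{lem:equi}
Let $H_n\to F$ in $\Omega$, let $c_n\to0$ in $\CC$, and let $\eta_n\to0$ in $[0,\infty)$. Suppose that the functions $\omega_n(g)=c_ne^{2H_n(g)-\eta_n\abs{g}}$ are bounded in $\ell^1(\Gamma)$. Then every weak-* limit point of the measures
\[
\sum_{g\in\Gamma}\omega_n(g)\,\delta_{(g,g^{-1})}
\]
on $\ov\Gamma\times\ov\Gamma$ has the form $c\,\nu\otimes\nu$, with $c\in\CC$ and $\nu$ an $F$-conformal measure. In particular, these measures tend to zero if $\lambda(F)\neq1$.
\end{lemma}

\begin{proof}
Since $\omega_n\to0$ pointwise, a limit point $\omega$ is supported on $\bd\Gamma\times\bd\Gamma$. For $x\in\Gamma$ and $f_1,f_2\in C(\ov\Gamma)$ we have
\[
\sum_g\omega_n(g)f_1(xg)f_2(g^{-1})=\sum_g\omega_n(x^{-1}g)f_1(g)f_2(g^{-1}x).
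\]
The ratio $\omega_n(x^{-1}g)/\omega_n(g)$ converges to $K_F(x,g)^2$ uniformly in $g$. Also $f_2(g^{-1}x)-f_2(g^{-1})\to0$ as $\abs{g}\to\infty$. Hence the measure $f_1\mapsto\omega(f_1\otimes f_2)$ is $F$-conformal for each $f_2$. As $\omega$ is invariant under the exchange of the two factors, the lemma follows from Proposition~\ref{prop:poincare}(3).
\end{proof}

\section{Continuation of the Green function}\label{sec:continuation}

\begin{theorem}[Continuation]\label{thm:continuation}
There are $\epsilon>0$ and a holomorphic map $s\mapsto F_s$ from the disc $\{\abs{s}<\epsilon\}$ to $\Omega$, taking the value $F_0$ at $0$, such that $G_s=e^{F_s}$ satisfies
\[
G_s=R_{\rho+s^2}\qquad\text{for }\Re s>0.
\]
Moreover, $F_{\bar s}=\ov{F_s}$, the derivative $\bd_sG_s(1)$ is negative at $0$, and $1-\lambda(F_s)$ has a simple zero at $0$.
\end{theorem}

We first construct and estimate a vector field on $\Omega$, and then integrate it.

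\subsection{The vector field}

For $F\in\Omega$ put
\[
U_F(x,y)=e^{-F(x,y)}M_F\big(K_F(x,\cdot)K_F(y,\cdot)\big).
\]
This is holomorphic in $F$ and symmetric in $x,y$. If $e^{2F}$ is summable, then
\begin{equation}\label{eq:U-sum}
U_F(x,y)=(1-\lambda(F))\sum_ze^{F(x,z)+F(z,y)-F(x,y)}.
\end{equation}

The base point can be moved. Let $M_F^w(f)=M_F(f(w\,\cdot))$. Then for all $F\in\Omega$,
\begin{equation}\label{eq:basepoint}
M_F^w(f)=M_F\big(K_F(w,\cdot)^2f\big).
\end{equation}
Indeed, this is clear when $e^{2F}$ is summable. By Lemma~\ref{lem:potential}(2) and \eqref{eq:ell}, summability holds in a neighborhood of $F^E-\eta\ell$ for $E\in(\rho,1]$ and $\eta>0$. Some of these points lie in $\Omega$, so \eqref{eq:basepoint} holds on $\Omega$ by the identity theorem. It follows that for every $w$,
\[
U_F(x,y)=M_F^w\big(e^{F(x,\cdot)+F(\cdot,y)-F(x,y)-2F(w,\cdot)}\big).
\]
Consequently $U_F(x,y)$ depends only on $x^{-1}y$, and we regard $U_F$ as a function on $\Gamma$.

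\begin{lemma}\label{lem:field}
Let $\theta\in[\alpha,2\alpha]$ and $\norm{F-F_0}_\theta<2\delta$. Then $U_F(g)\prec1$ for $\abs{g}\leq1$. For $x\sim x'$, $y\sim y'$ and $n=d(x,y)$ we have
\[
\Delta U_F\prec(1+n)e^{-\theta n}.
\]
\end{lemma}

\begin{proof}
The first bound holds because $M$ is bounded. For the second, we partition $\Gamma$ according to the projection to a fixed geodesic $[x,y]$.

Let $t(z)=\ell(x,z)-\ell(y,z)$, an element of $\cA$. Put $\chi_j(z)=\max\{0,1-\abs{t(z)-j}\}$ for $j\in\mathbb{Z}$, so that $\sum_j\chi_j=\one$. Since $t(z)\prec1+n$, only $O(1+n)$ of these functions are nonzero. By Lemma~\ref{lem:potential}(3), we have $t(z)=t(w)+O(1)$ if $w$ is a projection of $z$. Likewise $t(w')-t(w)=2\ell(w,w')+O(1)$ if $w'$ follows $w$ on $[x,y]$.

Fix $j$ with $\chi_j\neq0$, and let $Z_j$ consist of the support of $\chi_j$ in $\Gamma$ and its neighbors. By the last two estimates and \eqref{eq:ell}, the projections of the points of $Z_j$ lie within bounded distance of a single vertex $w=w_j\in[x,y]$. Write $n_1=d(x,w)$ and $n_2=d(w,y)$, so that $n_1+n_2=n$. For $z\in Z_j$ and $k=d(w,z)$ we then have, up to bounded errors,
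\begin{equation}\label{eq:tripod}
\begin{gathered}
d(x,z)=n_1+k,\qquad d(y,z)=n_2+k,\qquad(y,z)_x=n_1,\qquad(x,z)_y=n_2,\\
(x,y)_z=(x,w)_z=(y,w)_z=k.
\end{gathered}
\end{equation}

Define
\begin{align*}
u(z)&=F(x,z)+F(z,y)-F(x,y)-2F(w,z),\\
b_1(z)&=F(x',z)-F(x,z)-F(x',y)+F(x,y),\\
b_2(z)&=F(z,y')-F(z,y)-F(x,y')+F(x,y).
\end{align*}
By \eqref{eq:basepoint}, the contribution of $\chi_j$ to $\Delta U_F$ is $M_F^w(\Psi)$, where
\begin{align*}
\Psi&=\chi_je^u\big(1-e^{b_1}-e^{b_2}+e^{b_1+b_2-\Delta F}\big)\\
&=\chi_je^u\big((e^{b_1}-1)(e^{b_2}-1)+e^{b_1+b_2}(e^{-\Delta F}-1)\big).
\end{align*}
Let $\nabla$ denote the difference along an edge $z\sim z'$ with both ends in $Z_j$. Lemma~\ref{lem:potential} and \eqref{eq:tripod} give, on $Z_j$ and for $i=1,2$,
\[
u\prec1,\qquad b_i\prec e^{-\theta n_i},\qquad\nabla u\prec e^{-\theta k},\qquad\nabla\chi_j\prec e^{-\theta k},\qquad\nabla b_i\prec e^{-\theta(n_i+k)}.
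\]
The constant $\Delta F$ is $O(e^{-\theta n})$. Therefore $\Psi\prec e^{-\theta n}$ and $\nabla\Psi\prec e^{-\theta n}e^{-\alpha k}$. On every edge not contained in $Z_j$, the function $\Psi$ vanishes at both ends. So $\norm{\Psi(w\,\cdot)}_{\cA}\prec e^{-\theta n}$, and it remains to sum over $j$.
\end{proof}

\subsection{The flow}

The factor $1+n$ prevents $U$ from mapping into $\cB_\theta$. We absorb it by decreasing $\theta$ at a constant speed.

\begin{lemma}\label{lem:flow}
There are $\tau_0>0$ and a holomorphic map $\tau\mapsto F(\tau)$ from $\{\abs{\tau}<\tau_0\}$ to $\Omega$ such that, pointwise on $\Gamma$,
\begin{equation}\label{eq:ode}
F(\tau)=F_0-\int_0^\tau U_{F(t)}\,dt.
\end{equation}
Any pointwise continuous solution of \eqref{eq:ode} on an interval $[0,\tau_1]\subseteq[0,\tau_0)$ which satisfies $\norm{F(\tau)-F_0}_{2\alpha}\leq\delta$ is a restriction of this one.
\end{lemma}

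\begin{proof}
Let $L$ be large, and put $\tau_0=\alpha/L$ and $\theta(\tau)=2\alpha-L\abs{\tau}$. Consider the pointwise holomorphic families $F(\tau)$, $\abs{\tau}<\tau_0$, with $\norm{F(\tau)-F_0}_{\theta(\tau)}\leq\delta$. They form a complete metric space for the distance
\[
\sup_\tau\norm{F(\tau)-F'(\tau)}_{\theta(\tau)}.
\]
Each such family is bounded in $\cB_\alpha$, whose norm is determined by finite linear combinations of point evaluations. It is thus holomorphic as a map to $\cB_\alpha$. Hence the right-hand side of \eqref{eq:ode} is pointwise holomorphic.

For all integers $n\geq0$ we have
\begin{equation}\label{eq:gain}
\int_0^{\abs{\tau}}(1+n)e^{-\theta(t)n}\,dt\leq\frac{2+\alpha}{L}\,e^{-\theta(\tau)n}.
\end{equation}
Integrating along the segment $[0,\tau]$, Lemma~\ref{lem:field} shows that the integral in \eqref{eq:ode} has norm $O(1/L)$ in $\cB_{\theta(\tau)}$. If $F$ and $F'$ lie within $\delta$ of $F_0$ in $\cB_\theta$, Cauchy's estimate shows that $U_F-U_{F'}$ satisfies the bounds of Lemma~\ref{lem:field} multiplied by $\norm{F-F'}_\theta$. By \eqref{eq:gain}, the right-hand side of \eqref{eq:ode} is therefore a self-map of our space, with Lipschitz constant $O(1/L)$. For large $L$ it is a contraction. The same estimate on $[0,\tau_1]$ gives uniqueness.
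\end{proof}

\begin{proof}[Proof of the Continuation Theorem~\ref{thm:continuation}]
Let $E>\rho$ be close to $\rho$, so that $\norm{F^E-F_0}_{2\alpha}\leq\delta$ by \eqref{eq:FE-converges}. The identity $\bd_ER_E=-R_E*R_E$ and \eqref{eq:U-sum} give
\[
\bd_EF^E=-\frac{U_{F^E}}{1-\lambda(F^E)}.
\]
By Proposition~\ref{prop:poincare}(1), we have $\lambda(F^E)<1$ and $U_{F^E}(1)\asymp1$. Hence
\[
\tau(E)=\int_\rho^E\frac{dE'}{1-\lambda(F^{E'})}\asymp F_0(1)-F^E(1)
\]
is finite and increasing, and tends to $0$ as $E\downarrow\rho$. Let $E(\tau)$ be its inverse. Then $F^{E(\tau)}$ solves \eqref{eq:ode}, so it equals $F(\tau)$ for small $\tau\geq0$. The formula
\[
E(\tau)=\rho+\int_0^\tau\big(1-\lambda(F(t))\big)\,dt
\]
extends $E(\tau)$ holomorphically to a disc.

Since $U_{F_0}(1)>0$, we have $R_\rho(1)-R_{E(\tau)}(1)=c\tau+O(\tau^2)$ with $c>0$. By Theorem~\ref{thm:gouezel}, the same difference is asymptotic to a positive multiple of $(E(\tau)-\rho)^{1/2}$. Thus $E(\tau)-\rho$ vanishes to order exactly two at $0$. Its square root $s$, chosen positive for $\tau>0$, is a holomorphic coordinate near $0$.

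Let $F_s$ be $F(\tau)$ expressed in this coordinate. Then $F_s=F^{\rho+s^2}$ for small $s>0$. The identity theorem gives $F_{\bar s}=\ov{F_s}$, and $G_s=R_{\rho+s^2}$ for $\Re s>0$. The last two assertions follow from $c>0$ and $E'(\tau)=1-\lambda(F(\tau))$.
\end{proof}

\section{The principal and the complementary series}\label{sec:series}

We will decrease $\epsilon$ finitely many times. Write $K_s=K_{F_s}$, and for $a\in\CC[\Gamma]$ put $K_s[a]=\sum_xa(x)K_s(x,\cdot)\in\cA$.

\subsection{Spherical functions}

By the identity theorem,
\begin{equation}\label{eq:fundamental}
(\rho+s^2-P)G_s=\delta_1\qquad\text{for }\abs{s}<\epsilon.
\end{equation}
Cauchy's estimate and Lemma~\ref{lem:potential}(2) give
\begin{equation}\label{eq:compare}
F_s(g)-F_{s'}(g)\prec\abs{s-s'}(1+\abs{g}).
\end{equation}
Comparing $G_s$ with $G_{s'}\in\ell^2(\Gamma)$ for a small fixed $s'>0$, we may assume that
\begin{equation}\label{eq:growth}
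\sum_ge^{-\alpha\abs{g}/2}\abs{G_s(g)}^2\prec1\qquad\text{for }\abs{s}<\epsilon.
\end{equation}

The function $D_s=(G_{-s}-G_s)/s$ is holomorphic and even in $s$, and real on both axes. Since $D_0(1)>0$, we may assume that $D_s(1)$ does not vanish. The spherical function $\varphi_s=D_s/D_s(1)$ then satisfies $P\varphi_s=(\rho+s^2)\varphi_s$.

For fixed $x,y$, Lemma~\ref{lem:potential}(1) gives
\[
G_s(y,gx)=G_s(g)K_s(y,g)K_s(x,g^{-1})\big(1+O_{x,y}(e^{-\alpha\abs{g}})\big).
\]
Suppose that $s\neq0$, and that $\varphi_s$ is the matrix coefficient of a unit vector $\one$ in a unitary representation $\pi_s$. Then $\pi_s(\mu)\one=(\rho+s^2)\one$ if $\one$ is cyclic. For $v=\pi_s(a)\one$ and $w=\pi_s(b)\one$, with $a,b\in\CC[\Gamma]$, we obtain
\begin{equation}\label{eq:coefficient}
\begin{split}
sD_s(1)\langle\pi_s(g)v,w\rangle
={}&G_{-s}(g)\,K_{-s}[\bar b](g)\,K_{-s}[a](g^{-1})\\
&-G_s(g)\,K_s[\bar b](g)\,K_s[a](g^{-1})\\
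&+O_{a,b}\big(e^{-\alpha\abs{g}}(\abs{G_s(g)}+\abs{G_{-s}(g)})\big).
\end{split}
\end{equation}

\subsection{The principal series}

Let $s=it$ with $0<\abs{t}<\epsilon$, and let $z=s+\sigma$ with $\sigma>0$ small. The resolvent identity reads
\begin{equation}\label{eq:ward}
\sigma\sum_gG_z(x,g)\ov{G_z(y,g)}=\frac{G_{\bar z}(x,y)-G_z(x,y)}{4it}.
\end{equation}
The right-hand side tends to $D_s(x,y)/4$ as $\sigma\downarrow0$. In particular $\sum_g\abs{G_z(g)}^2\asymp_s1/\sigma$. Taking $\sigma=1/n$ and using \eqref{eq:compare}, we get
\begin{equation}\label{eq:linear}
\sum_{\abs{g}\leq n}\abs{G_s(g)}^2\prec_sn\qquad(n\geq1).
\end{equation}

By Lemma~\ref{lem:equi} and Proposition~\ref{prop:poincare}(3), the probability measures on $\Gamma$ proportional to $\abs{G_z}^2$ converge to the unique $\Re F_s$-conformal probability measure $\nu_s$. We have $\nu_{-s}=\nu_s$. Conformality makes
\[
[\pi_s(x)v](\xi)=K_s(x,\xi)\,v(x^{-1}\xi)
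\]
a unitary representation on $L^2(\bd\Gamma,\nu_s)$. Passing to the limit in \eqref{eq:ward} gives
\[
\langle\pi_s(x)\one,\pi_s(y)\one\rangle=\varphi_s(x,y).
\]
It also exhibits $\varphi_s$ as a pointwise limit of positive definite coefficients of the regular representation.

\begin{lemma}\label{lem:resonance}
If $\epsilon$ is small and $\abs{s},\abs{s'}<\epsilon$, then $\lambda\big(\frac12(F_s+F_{s'})\big)=1$ if and only if $s+s'=0$.
\end{lemma}

\begin{proof}
The existence of $\nu_s$ gives the equality for imaginary $s\neq0$ and $s'=-s$. By the identity theorem, $1-\lambda(\frac12(F_s+F_{s'}))=(s+s')V(s,s')$ with $V$ holomorphic. Since $1-\lambda(F_s)$ has a simple zero, $V(0,0)\neq0$.
\end{proof}

\begin{lemma}\label{lem:cyclic}
For $\abs{s}<\epsilon$, the functions $K_s(x,\cdot)$, $x\in\Gamma$, span a dense subspace of $C(\bd\Gamma)$.
\end{lemma}

\begin{proof}
Let $f\in\cA$ and $a_s=(\rho+s^2-P)(G_sf)$. By \eqref{eq:fundamental},
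\[
a_s(g)=f(1)\delta_1(g)+\sum_y\mu(g,y)G_s(y)(f(g)-f(y))\prec_fe^{-\alpha\abs{g}}\abs{G_s(g)}.
\]
If $\Re s>0$, then $G_sf\in\ell^2(\Gamma)$. Applying the resolvent to $a_s$ gives
\begin{equation}\label{eq:reproduce}
f(z)=\sum_ga_s(g)K_s(g,z)\qquad(z\in\Gamma).
\end{equation}
Let $w$ be a projection of $g$ to $[1,z]$. Then $G_s(g)K_s(g,z)\prec\abs{G_s(w,g)}^2$ by Lemma~\ref{lem:potential}(4), and $\abs{g}=\abs{w}+d(w,g)+O(1)$. So \eqref{eq:growth} yields
\[
\sum_{\abs{g}>n}\abs{a_s(g)K_s(g,z)}\prec_fe^{-\alpha n/2}\sum_{w\in[1,z]}e^{-\alpha\abs{w}/2}\sum_ue^{-\alpha\abs{u}/2}\abs{G_s(u)}^2\prec e^{-\alpha n/2},
\]
uniformly in $z$ and $s$. Thus \eqref{eq:reproduce} extends to all $\abs{s}<\epsilon$ and $z\in\ov\Gamma$, with uniform convergence.
\end{proof}

For imaginary $s\neq0$, the vector $\one$ is therefore cyclic, and $\pi_s$ is tempered. Since $\varphi_s=\varphi_{-s}$, the formula $JK_s[a]=K_{-s}[a]$ defines a unitary operator $J$ on $L^2(\bd\Gamma,\nu_s)$ which intertwines $\pi_s$ with $\pi_{-s}$.

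Following \cite{KS}, a \emph{perfect boundary realization} of a representation is a unitary equivalence with a representation that carries a covariant action of $C(\bd\Gamma)$. Two such realizations are \emph{equivalent} if they induce the same action of $C(\bd\Gamma)$ on the original space.

\begin{proposition}
For imaginary $s\neq0$, the identity and $J$, together with the action of $C(\bd\Gamma)$ by multiplication, are inequivalent perfect boundary realizations of $\pi_s$.
\end{proposition}

\begin{proof}
If they were equivalent, $J$ would commute with all multiplication operators. As $J\one=\one$, it would be the identity. Then $K_s=K_{-s}=\ov{K_s}$ almost everywhere, and $\nu_s$ would be $F_s$-conformal. This contradicts Lemma~\ref{lem:resonance} and Proposition~\ref{prop:poincare}(3).
\end{proof}

\subsection{The complementary series}

For real $s$, positivity comes from the classical ground state transform, applied to the second branch of the Green function.

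\begin{proposition}\label{prop:complementary}
For $0<s<\epsilon$, the function $\varphi_s$ is positive definite. The associated cyclic representation $\pi_s$ satisfies $\norm{\pi_s(\mu)}=\rho+s^2$, and so is not tempered.
\end{proposition}

\begin{proof}
Put $E=\rho+s^2$ and $h=G_{-s}>0$. Consider the nonnegative Hermitian form
\[
\cE(f,k)=h(1)f(1)\ov{k(1)}+\frac12\sum_{x,y}\mu(x,y)h(x)h(y)(f(x)-f(y))\ov{(k(x)-k(y))}
\]
on $\cA$. By \eqref{eq:growth}, the sum $\sum_{x,y}\mu(x,y)h(x)h(y)\abs{f(x)-f(y)}$ is finite. We may therefore use \eqref{eq:fundamental} and sum by parts, which gives
\[
\cE(f,k)=\sum_x[(E-P)(hf)](x)\,h(x)\ov{k(x)}\qquad(f,k\in\cA).
\]
Let $a\in\CC[\Gamma]$ and $f=K_{-s}[a]$. Then $(E-P)(hf)=a$, so
\[
\cE(f,f)=\sum_{x,y}a(x)\ov{a(y)}\,G_{-s}(x,y).
\]
For finitely supported $u$ we obtain
\[
0\leq\cE(f-u/h,f-u/h)=\cE(f,f)-2\Re\langle a,u\rangle+\langle(E-P)u,u\rangle.
\]
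Letting $u$ tend to $(E-P)^{-1}a$ in $\ell^2(\Gamma)$, we conclude that
\[
\sum_{x,y}a(x)\ov{a(y)}\,\big(G_{-s}(x,y)-G_s(x,y)\big)\geq0.
\]
This proves positive definiteness.

By \eqref{eq:fundamental} we have $PG_{\pm s}\leq EG_{\pm s}$, and hence
\begin{equation}\label{eq:superharmonic}
\sum_g\mu^{*n}(g)G_{\pm s}(g)\leq E^nG_{\pm s}(1).
\end{equation}
With \eqref{eq:coefficient}, this gives $\langle\pi_s(\mu)^nv,v\rangle\prec_{v,s}E^n$ for $v$ in a dense subspace. So the self-adjoint operator $\pi_s(\mu)$ has norm at most $E$, and $E$ is one of its eigenvalues.
\end{proof}

For negative $s$ we set $\pi_s=\pi_{-s}$.

\subsection{Irreducibility}

As for free groups \cite{FTP,FTS}, we recover the projection onto the cyclic vector from the resolvent of $\pi_s(\mu)$.

\begin{theorem}\label{thm:irreducible}
For real or imaginary $s$ with $0<\abs{s}<\epsilon$, the representation $\pi_s$ is irreducible. Two of these representations, $\pi_s$ and $\pi_{s'}$, are equivalent if and only if $s'=\pm s$.
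\end{theorem}

\begin{proof}
Assume that $s,s'\in i(0,\epsilon)$, or that $s=s'\in(0,\epsilon)$. Let $Q$ be the projection onto the eigenspace of $\pi_s(\mu)$ for $\rho+s'^2$, and put $z=s'+\sigma$. By the spectral theorem, and Proposition~\ref{prop:complementary} in the real case,
\[
Q=\lim_{\sigma\downarrow0}(z^2-s'^2)\big(\rho+z^2-\pi_s(\mu)\big)^{-1}
\]
in the strong operator topology. Let $v=\pi_s(a)\one$ and $w=\pi_s(b)\one$. We claim that for small $\sigma$,
\begin{gather}
\big\langle(\rho+z^2-\pi_s(\mu))^{-1}v,w\big\rangle=\sum_gG_z(g)\langle\pi_s(g)v,w\rangle,\label{eq:resolvent}\\
\sum_g\abs{G_z(g)}\,\abs{G_{\pm s}(g)}\prec_{s,s'}1/\sigma.\label{eq:mass}
\end{gather}
In the real case, both follow from the Neumann series, \eqref{eq:coefficient} and \eqref{eq:superharmonic}.

In the imaginary case $\rho+z^2$ is not real. So there are polynomials $q_n$ of degree at most $n$ which converge to $x\mapsto(\rho+z^2-x)^{-1}$ exponentially fast on $[-1,1]$. The functions $q_n(P)\delta_1$ are supported in balls of radius $O(n)$, and converge to $G_z$ exponentially fast in $\ell^2(\Gamma)$. By \eqref{eq:coefficient} and \eqref{eq:linear}, the $\ell^2$-norm of $\langle\pi_s(\cdot)v,w\rangle$ on these balls grows at most like $\sqrt n$. We may thus pass to the limit in the analogue of \eqref{eq:resolvent} for $q_n$.

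Next, \eqref{eq:ward} and Proposition~\ref{prop:poincare}(1) give $1-\lambda(\Re F_z)\asymp_{s'}\sigma$. Since $\lambda$ is locally Lipschitz, the same holds for $\Re F_z+c\sigma\ell$, with a small constant $c=c(s')>0$. Hence $\sum e^{2c\sigma\ell}\abs{G_z}^2\prec_{s'}1/\sigma$. By \eqref{eq:linear} and \eqref{eq:ell} we also have $\sum e^{-2c\sigma\ell}\abs{G_{\pm s}}^2\prec_{s,s'}1/\sigma$. The Cauchy--Schwarz inequality now gives \eqref{eq:mass}.

Insert \eqref{eq:coefficient} into \eqref{eq:resolvent}, and multiply by $z^2-s'^2=O(\sigma)$. The error term contributes $o(1)$ by \eqref{eq:growth}. By \eqref{eq:mass}, Lemma~\ref{lem:equi} applies to the weights $(z^2-s'^2)G_zG_{\pm s}$, with $F=\frac12(F_{s'}+F_{\pm s})$. In view of Lemma~\ref{lem:resonance}, the term with $G_s$ tends to zero, and so does the term with $G_{-s}$ unless $s'=s$. Thus $Q=0$ if $s'\neq s$. If $s'=s$, there are a constant $c'$ and a measure $\nu$, independent of $a$ and $b$, such that
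\[
\langle Qv,w\rangle=c'\,\nu(K_{-s}[\bar b])\,\nu(K_{-s}[a]).
\]
So $Q$ has rank at most one. It fixes the cyclic vector $\one$ and belongs to $\pi_s(\Gamma)''$, which proves irreducibility.

The eigenvalues of $\pi_s(\mu)$ in $(\rho-\epsilon^2,\rho)$ distinguish the members of the principal series, up to the sign of $s$. The norm of $\pi_s(\mu)$ distinguishes the members of the complementary series from each other and from the principal series.
\end{proof}

\subsection{Asymptotic Schur orthogonality relations}

\begin{theorem}\label{thm:schur}
Let $s$ be imaginary with $0<\abs{s}<\epsilon$, and put $Z(\eta)=\sum_ge^{-\eta\abs{g}}\varphi_s(g)^2$. For $f_1,f_2\in C(\ov\Gamma)$, and $v_1,v_2,w_1,w_2$ in the dense subspace $\pi_s(\CC[\Gamma])\one$, we have
\begin{multline*}
\lim_{\eta\downarrow0}\frac1{Z(\eta)}\sum_ge^{-\eta\abs{g}}f_1(g)f_2(g^{-1})\langle\pi_s(g)v_1,w_1\rangle\ov{\langle\pi_s(g)v_2,w_2\rangle}\\
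=\tfrac12\langle f_2Jv_1,Jv_2\rangle\ov{\langle w_1,f_1w_2\rangle}+\tfrac12\langle f_2v_1,v_2\rangle\ov{\langle Jw_1,f_1Jw_2\rangle}.
\end{multline*}
\end{theorem}

\begin{proof}
The sum $Z_0(\eta)=\sum_ge^{-\eta\abs{g}}\abs{G_s(g)}^2$ is finite by \eqref{eq:linear}. It tends to infinity as $\eta\downarrow0$, because $\lambda(\Re F_s)=1$. Normalize by $Z_0(\eta)$, and expand both matrix coefficients using \eqref{eq:coefficient}. On $\bd\Gamma$ we have
\[
K_s[a]=v,\qquad K_{-s}[a]=Jv,\qquad K_{-s}[\bar b]=\ov w,\qquad K_s[\bar b]=\ov{Jw}.
\]
The error terms are negligible by \eqref{eq:growth}. The two cross terms have the weights $e^{-\eta\abs{g}}G_{\pm s}(g)^2/Z_0(\eta)$, and tend to zero by Lemmas~\ref{lem:equi} and~\ref{lem:resonance}. The two remaining terms have the weight $e^{-\eta\abs{g}}\abs{G_s(g)}^2/Z_0(\eta)$, which equidistributes to $\nu_s\otimes\nu_s$.

The limit is therefore $2\abs{sD_s(1)}^{-2}$ times the asserted one. Taking all functions and vectors equal to $\one$ shows that $Z(\eta)/Z_0(\eta)$ tends to this same constant.
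\end{proof}

\section{Application to the spectrum}\label{sec:spectrum}

We may assume that $\epsilon^2<\rho$. Let $I=(\rho-\epsilon^2,\rho]$. For $E=\rho+s^2$ put $\psi_E=D_s/(2\pi)$. Since $D_s$ is even in $s$, the function $\psi_E(g)$ is holomorphic in $E$ on the disc $\abs{E-\rho}<\epsilon^2$.

\begin{theorem}\label{thm:plancherel}
The spectrum of $P$ in $I$ is purely absolutely continuous. For every Borel set $B\subseteq I$,
\begin{equation}\label{eq:density}
\langle\one_B(P)\delta_x,\delta_y\rangle=\int_B\sqrt{\rho-E}\;\psi_E(x,y)\,dE,
\end{equation}
and $\psi_E(1)>0$ on $I$. The map $\one_I(P)\delta_x\mapsto(\pi_{it}(x)\one)_t$ extends to a $\Gamma$-equivariant unitary operator
\[
\one_I(P)\ell^2(\Gamma)\longrightarrow\int_{(0,\epsilon)}^{\oplus}L^2(\bd\Gamma,\nu_{it})\,\frac{t^2D_{it}(1)}{\pi}\,dt,
\]
which transforms $P$ into multiplication by $\rho-t^2$.
\end{theorem}

\begin{proof}
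Let $E=\rho-t^2$ with $0<t<\epsilon$. By the Continuation Theorem, $R_{E\pm i\eta}(g)$ converges to $G_{\pm it}(g)$ as $\eta\downarrow0$, locally uniformly in $t$. Stone's formula shows that on the interior of $I$ the spectral measures have the density
\[
\frac{G_{-it}(x,y)-G_{it}(x,y)}{2\pi i}=t\,\psi_E(x,y).
\]
There is no atom at $\rho$, since $R_E(1)$ stays bounded as $E\downarrow\rho$. This proves \eqref{eq:density}, and absolute continuity follows because the vectors $\delta_x$ span a dense subspace.

We give the field of Hilbert spaces the measurable structure generated by the sections $\pi_{it}(x)\one$. The substitution $E=\rho-t^2$ in \eqref{eq:density} shows that our map is isometric, and it is clearly equivariant. It transforms $P$ as stated, since $\pi_{it}(\mu)\one=(\rho-t^2)\one$. Its range is thus invariant under multiplication by bounded measurable functions of $t$. By Lemma~\ref{lem:cyclic}, the range contains a countable family of sections which is total in every fiber. So the map is onto.
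\end{proof}

The leading term in the next corollary is the local limit theorem of \cite{Gouezel}.

\begin{corollary}
Suppose that $\mu(1)>0$. For each $g\in\Gamma$ there are real numbers $c_k(g)$, with $c_0(g)>0$, such that for every $m\geq1$
\[
\mu^{*n}(g)=\rho^nn^{-3/2}\Big(\sum_{k<m}c_k(g)n^{-k}+O_{g,m}(n^{-m})\Big).
\]
\end{corollary}

\begin{proof}
The operator $P-\mu(1)$ has a nonnegative kernel, so its norm is the top of its spectrum, namely $\rho-\mu(1)$. Hence the spectrum of $P$ lies in $[-\rho+2\mu(1),\rho]$. Up to an exponentially smaller term, $\mu^{*n}(g)$ is therefore $\int_IE^n\sqrt{\rho-E}\,\psi_E(g)\,dE$. Substituting $E=\rho e^{-u}$ and applying Watson's lemma gives the expansion, with $c_0(g)$ a positive multiple of $D_0(g)$.

The function $D_0=-2\bd_sG_s|_{s=0}$ is nonnegative, because $R_E$ decreases in $E$. It satisfies $PD_0=\rho D_0$ and $D_0(1)>0$, so it is positive everywhere.
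\end{proof}

\begin{remark}
Suppose that $\Gamma$ acts with finite stabilizers on a connected locally finite graph, transitively on its vertices. Fix a vertex $o$, and let $\mu$ be uniform on the set of $g$ for which $go$ is adjacent to $o$. Then $P$ is the direct sum of the simple random walk operator of the graph and a zero operator. In particular, the adjacency operator of every regular tessellation of the hyperbolic plane by compact polygons has an interval of purely absolutely continuous spectrum ending at its norm.
\end{remark}

\end{document}
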